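# Polynomial Relaxation of Noisy Consensus with Reflections on Every $n$-Sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under noise, the gradient consensus protocol on the $n$-sphere has the ferromagnetic $O(n+1)$ model as its stationary law. This paper proves that the law is reached in polynomial time once the agents also perform Wolff's cluster reflections, and that the reflections alone suffice. The bound holds for every undirected graph, all nonnegative gains, every noise level and every $n\ge1$. It is a polynomial of absolute degree in the number of agents, the dimension and the total gain-to-noise ratio. Polynomial-time sampling and estimation of the partition function follow for vector ferromagnets with any number of components. For $n\ge2$ and low noise the reflections can be omitted, and we determine the order of the relaxation time on every connected graph.

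## I. Introduction

Let $N$ agents move on the unit sphere $\mathcal S^n$, each steering towards its neighbors in a graph. Markdahl, Thunberg and Gonçalves [1] proved that for $n\ge2$ the agents agree from almost every initial state, whatever the connected graph. Their theorem extends to all simply connected real Stiefel manifolds [2]. It fails on multiply connected manifolds [3] and, in discrete time, on directed graphs [4]. These results concern noiseless agents and infinite time.

Noisy agents never agree exactly. They approach the Gibbs measure of the ferromagnetic $O(n+1)$ model, known as the XY model for $n=1$ and the Heisenberg model for $n=2$. The counterpart of graph-independent consensus is that this measure be approached in polynomial time on every graph. The critical points of the potential no longer decide the matter, since a large network can undergo phase transitions as the noise varies.

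Bounds for local dynamics are known at high noise [5], [6], on the complete graph [7], and on paths and cycles [8]. Caputo, Ott and Shapira [8] point out that a polynomial bound at every temperature is open even on lattice boxes. In practice one uses the cluster reflections of Wolff [9]. For Ising spins, which correspond to $n=0$, the partition function can be approximated on every graph [10], and cluster dynamics mix in polynomial time [11], [12]. For vector spins, XY sampling and a reduction valid at general temperature are discussed in [13], and there is a quantum algorithm for quantum Heisenberg systems [14]. We know of no published bound for Wolff's algorithm with $n\ge1$ that covers all graphs and temperatures, and of no polynomial-time sampler for general $n$.

The main contribution of this paper is such a bound, for all $n$ at once and with polynomial dependence on $n$. Its central step reduces the sphere to the circle by means of a Lee–Yang theorem. That theorem is classical for $n\le2$ [15]–[17]. For larger $n$, the published versions known to us require anisotropic couplings [16] or a chain [18], so we prove the form that we need. Decomposing a variance along a sequence of measurements is a localization scheme in the sense of [19]. The idea of passing the resulting imbalance through a defect, at a cost controlled by a signature inequality, is borrowed from work on common bases of two matroids [20], [21]. The path arguments follow [10]–[12], [22].

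## II. Problem Description

Coordinates on $\mathbb R^{n+1}$ and $\mathbb C^{n+1}$ are numbered $0,\dots,n$, with basis $e_0,\dots,e_n$. The product $u\cdot v$ is bilinear and $u^2=u\cdot u$. Spheres carry the uniform probability measure, and $\nabla$ is the intrinsic gradient. We write $x_{-i}$ for all components of $x$ except the $i$th.

### A. Noisy Consensus on the $n$-Sphere

**System 1.** There are $N\ge2$ agents with states $x_i\in\mathcal S^n$, $n\ge1$, symmetric gains $f_{ij}\ge0$ with $f_{ii}=0$, and an inverse noise level $\beta>0$. The edges of the graph are the pairs with $f_{ij}>0$. Set
$$J_{ij}=\beta f_{ij},\qquad H(x)=\sum_{i<j}J_{ij}\,x_i\cdot x_j,\qquad \mu(dx)\propto e^{H(x)}dx,\qquad L=N+n+\sum_{i<j}J_{ij}.$$

We write $A\lesssim B$ if $A\le L^cB$ for an absolute constant $c$. Since $L\ge3$, this absorbs absolute factors.

**Algorithm 2.** Agent $i$ follows the drift $(I-x_ix_i^\top)\sum_jf_{ij}x_j$ and an independent Brownian motion on $\mathcal S^n$ with generator $\beta^{-1}\Delta$.

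This is the constant-gain protocol of [1] with noise added. It is reversible for $\mu$, with Dirichlet form $\beta^{-1}\mathsf D(\varphi)$, where $\mathsf D(\varphi)=\mathbb E|\nabla\varphi|^2$.

**Algorithm 3** (U. Wolff [9]). At the times of a Poisson process of rate one, a uniformly chosen agent draws a uniform axis $a\in\mathcal S^n$. Each edge is opened independently with probability
$$1-\exp\bigl(-2J_{ij}\max\{0,(a\cdot x_i)(a\cdot x_j)\}\bigr).$$
Every agent in the open component of the chosen agent replaces $x_i$ by $x_i-2(a\cdot x_i)a$.

The component can be explored by passing the axis from neighbor to neighbor. This process is also reversible for $\mu$. Its Dirichlet form is $\mathsf W(\varphi)=\frac12\mathbb E(\varphi(x)-\varphi(x'))^2$, where $x\sim\mu$ and $x'$ is the result of one move. We write $\mathsf W_a$ for the form with the axis fixed.

### B. Problem Statement

**Definition 4** (Relaxation time). The relaxation time $\tau$ of a process reversible for $\mu$ is the least constant such that $\operatorname{Var}\varphi$ is at most $\tau$ times the Dirichlet form of $\varphi$, for all $\varphi$.

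Uniform initial states have density at most $e^{2L}$ with respect to $\mu$. Starting from them, the total variation distance to $\mu$ at time $t$ is therefore at most $e^{L-t/\tau}$.

**Problem 5.** Bound $\tau$ by a polynomial in $L$, with no condition on the graph, the noise level or the dimension.

## III. Relaxation of the Closed Loop

Let $\mathsf V(\varphi\mid Y)=\mathbb E\operatorname{Var}(\varphi\mid Y)$. This is the squared $L^2$ distance from $\varphi$ to the functions of $Y$. It decreases when more is conditioned on, and it changes by at most a bounded factor when the joint density does. Define
$$\mathsf G(\varphi)=\sum_i\mathsf V(\varphi\mid x_{-i}),\qquad \mathsf R_a(\varphi)=\mathsf V\bigl(\varphi\mid (x_i-(a\cdot x_i)a)_{i=1}^N\bigr).$$
The first form resamples one agent. The second resamples the signs of all the numbers $a\cdot x_i$.

If $\varphi$ is a function of a pair $(Y,Y')$ with maximal correlation $\rho<1$, then
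$$\operatorname{Var}\varphi\le(1-\rho)^{-1}\bigl(\mathsf V(\varphi\mid Y)+\mathsf V(\varphi\mid Y')\bigr).\tag{1}$$
Indeed, on centered functions the sum of the two conditional expectations has norm at most $1+\rho$. For $\rho=0$ this is the Efron–Stein inequality.

### A. Probe Design

A *probe* is a binary measurement of one agent. Probes are independent given $x$, and they serve only in the proof. Write $x_i=(y_i,s_i)$ as follows.

- If $n\ge2$, let $y_i=(x_i^2,\dots,x_i^n)$ and let $s_i$ be the angle of $(x_i^0,x_i^1)$. For each $i$ and each $b\ge2$, take $M$ probes that return $\pm$ with probabilities $(1\pm x_i^b)/2$.
- If $n=1$, let $x_i=(s_i^0\cos y_i,\,s_i^1\sin y_i)$ with $y_i\in[0,\pi/2]$ and $s_i\in\{\pm1\}^2$. For each $i$, take $M$ probes that return $b\in\{0,1\}$ with probability $(x_i^b)^2$.

In both cases the uniform measure makes $y_i$ uniform on a convex set and independent of $s_i$. Let $\sigma=(\sigma_1,\dots,\sigma_T)$ list the outcomes of all probes.

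**Proposition 6.** There is an absolute constant $c_0\ge5$ such that, for $M=\lceil L^{c_0}\rceil$ and every $r$,
$$\mathsf V(\varphi\mid\sigma_{-r})\le2\,\mathsf V(\varphi\mid y)+2\,\mathsf G(\varphi).$$

*Proof.* Given $\sigma_{-r}$, the law of $x$ is proportional to $e^H\prod_i\lambda_i(dy_i)\,ds_i$. Here $\lambda_i$ is a probability measure on a convex set, and its negative log-density has Hessian at least $mI$ with $m=M/8$. Let $y_i^*$ be its mean. The Brascamp–Lieb inequality and Herbst's argument [23] give
$$\int e^{\theta|y_i-y_i^*|}d\lambda_i\le\exp\bigl(\theta\sqrt{n/m}+\theta^2/2m\bigr),\qquad\theta\ge0.$$
Put $u=3L|y_i-y_i^*|^{1/2}$ and use $\sqrt z\le\delta+z/\delta$ with $\delta=L^{-9}$. For large $c_0$ we obtain $\int e^{3u}d\lambda_i\le1+1/(10N^2)$.

Replacing $y_i^*$ by $y_i$ changes $H$ by at most $u$. Hence, given any set of the other variables, $y_i$ has a density proportional to $e^g$ with respect to $\lambda_i$, where $|g|\le u$. Any two such densities $p,p'$ satisfy
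$$\int\frac{p^2}{p'}d\lambda_i\le\Bigl(\int e^ud\lambda_i\Bigr)^3\int e^{3u}d\lambda_i\le1+\frac1{4N^2}.$$
A squared maximal correlation is at most the mean $\chi^2$ divergence of the conditional law from the marginal law. Thus, given $\sigma_{-r}$ and $y_{>i}$, the maximal correlation of $y_i$ and $(y_{<i},s)$ is at most $1/(2N)$.

Let $V_i=\mathsf V(\varphi\mid\sigma_{-r},y_{>i})$. By (1),
$$V_i\le\bigl(1-\tfrac1{2N}\bigr)^{-1}\bigl(V_{i-1}+\mathsf V(\varphi\mid x_{-i})\bigr).$$
Iterate from $V_0=\mathsf V(\varphi\mid y)$ to $V_N$. ∎

This value of $M$ is fixed from now on, so $T\lesssim1$.

### B. Main Result

**Theorem 7.** There is an absolute constant $c$ with the following property. For every $n\ge1$, every graph, all nonnegative gains and every $\beta>0$, System 1 under Algorithm 3 has relaxation time at most $L^c$. The same bound holds when Algorithms 2 and 3 run together.

The proof is completed in Section V-D. We show that no observable can be almost determined by the probes. By Proposition 6, it then suffices to control the variance given $y$. On $\mathcal S^n$ this leaves a system on the circle, and on the circle it leaves two Ising models, whose signs the reflections resample. The first reduction rests on the absence of complex zeros, and the second on a representation by random permutations.

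## IV. Zeros of the Partition Function

Define the tube
$$\mathcal T=\{k\in\mathbb C^{n+1}:\operatorname{Re}k^0>|\operatorname{Im}(k^1,\dots,k^n)|\}.$$
We repeatedly use Hurwitz's theorem: a locally uniform limit of holomorphic functions without zeros on a domain either has no zeros or vanishes identically.

**Proposition 8.** If a polynomial $F$ has no zeros in $\mathcal T$, then neither has $e^{t\Delta}F$ for any $t\ge0$, where $\Delta=\sum_b\partial_b^2$.

*Proof.* Substitute $k=(w^0,\mathrm iw^1,\dots,\mathrm iw^n)$. Then $\Delta$ becomes the wave operator $\Box$ of the form $[\eta,\eta]=(\eta^0)^2-\sum_{b\ge1}(\eta^b)^2$. The tube becomes $\mathcal U=\{\operatorname{Re}w\in\mathcal C\}$, where $\mathcal C$ is the open forward cone. Write $G_t=e^{t\Box}G$ and fix $t_1>0$.

Let $\mathcal P$ be the set of polynomials of degree at most $\deg F$ without zeros in $\mathcal U$. It is invariant under imaginary translations and under Lorentz transformations that preserve $\mathcal C$, and these commute with $\Box$. The set $\mathcal P\cup\{0\}$ is closed.

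If a polynomial $G$ of bounded degree has no zeros within distance $\varrho$ of $w$, then
$$|\partial^\gamma G(w)|\le C\varrho^{-|\gamma|}|G(w)|,\tag{2}$$
where $C$ depends on the degree and on $n$. To see this, factorize $G$ along complex lines through $w$ and apply Cauchy's estimates.

Let $B$ be the set of $\lambda>0$ such that $G_t(\lambda e_0)=0$ for some $G\in\mathcal P$ and $t\in[0,t_1]$. The symmetries move any $w\in\mathcal U$ to $\lambda e_0$ with $\lambda^2=[\operatorname{Re}w,\operatorname{Re}w]$. It therefore suffices to show that $B$ is empty.

By (2), $|G_t-G|\le C'\lambda^{-2}|G|$ at $\lambda e_0$ for large $\lambda$, so $B$ is bounded. It is closed in $(0,\infty)$, since the elements of $\mathcal P$ of unit norm form a compact set. Suppose that it is nonempty, with maximum $\lambda_*$. Then no $G_t$ vanishes on
$$\mathcal U_*=\{w\in\mathcal U:[\operatorname{Re}w,\operatorname{Re}w]>\lambda_*^2\}.$$

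Choose $G^*\in\mathcal P$ and $t_*\in[0,t_1]$ with $G^*_{t_*}(\lambda_*e_0)=0$. Let $p$ be the top homogeneous part of $G^*$, of degree $d$. Scaling and Hurwitz's theorem give $p(e_0)\ne0$. Let $\mathcal P_p$ be the closed set of elements of $\mathcal P$ with top part $p$. For $G\in\mathcal P_p$, all roots of $z\mapsto G(ze_0)$ have $\operatorname{Re}z\le0$. Hence
$$|G(\lambda e_0)|\ge|p(e_0)|\lambda^d.\tag{3}$$

Fix $\lambda>\lambda_*$ and minimize $e^t|G_t(\lambda e_0)|$ over $\mathcal P_p\times[0,t_1]$. By (2) the sublevel sets are compact, so the minimum is attained at some $(G,t)$, and it is positive. We claim that $t=0$.

Let $u=\log G_t$ near $\lambda e_0$. Imaginary translates of $G$ belong to $\mathcal P_p$. At $\lambda e_0$, minimality thus shows that $g=(\partial_bu)_b$ is real and that $Q=-\operatorname{Re}(\partial_b\partial_{b'}u)_{b,b'}$ is positive semidefinite.

Take $\ell\in\mathcal C$ with $[\ell,\ell]=1$. The roots $z_j$ of $z\mapsto G_t(\lambda e_0+z\ell)$ have negative real parts, because $\lambda e_0+z\ell\in\mathcal U_*$ otherwise. With $a_j=-1/z_j$ we get
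$$g\cdot\ell=\sum_j\operatorname{Re}a_j\ge0,\qquad Q(\ell,\ell)=\sum_j\operatorname{Re}(a_j^2)\le(g\cdot\ell)^2.$$
Completing $\ell$ to a Lorentz frame gives $\operatorname{Re}\Box u\ge-Q(\ell,\ell)\ge-(g\cdot\ell)^2$. The vector $g$ lies in the closure of $\mathcal C$, so the infimum of $(g\cdot\ell)^2$ over $\ell$ is $[g,g]$. Therefore
$$\operatorname{Re}\partial_tu=\operatorname{Re}\Box u+[g,g]\ge0.$$
If $t>0$, minimality would require $1+\operatorname{Re}\partial_tu\le0$. This proves the claim.

By (3), $e^{t_*}|G^*_{t_*}(\lambda e_0)|\ge|p(e_0)|\lambda^d$. Letting $\lambda\downarrow\lambda_*$ gives a contradiction. ∎

**Proposition 9.** For any agents $i_1,\dots,i_m$, with repetitions allowed,
$$\int e^{\sum_ik_i\cdot x_i}\prod_{r=1}^m(\kappa_r+x_{i_r})^2\,d\mu\ne0\qquad\text{if all }k_i,\kappa_r\in\mathcal T.$$

*Proof.* Let $g$ be a standard real Gaussian vector. For a polynomial in several vector variables, consider the operation of adding the same $\sqrt t\,g$ to two of the variables and taking the expectation. This preserves the absence of zeros on the product of tubes. To check it at a given point, add $k-\epsilon e_0$ to both variables with $\epsilon>0$ small, apply Proposition 8 in $k$, and set $k=\epsilon e_0$.

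The product formula for Bessel functions gives
$$j(k):=\int_{\mathcal S^n}e^{k\cdot x}dx=\prod_{l\ge1}\bigl(1+k^2/\zeta_l^2\bigr),\qquad\zeta_l>0.$$
On $\mathcal T$ we have $k^2\notin(-\infty,0]$, since a real vector Lorentz-orthogonal to a timelike vector is spacelike or zero. The partial products $j_R$ thus have no zeros in $\mathcal T$. They also satisfy $|j_R(k)|\le e^{|k|}$.

Start from $\prod_ij_R(k_i)\prod_r(k_r')^2$. Apply the operation to each pair $(k_i,k_j)$ with time $J_{ij}$, and to each pair $(k_{i_r},k_r')$ with time $t$. Let $R\to\infty$ and put $k_r'=t\kappa_r$. For a unit vector $x$,
$$\mathbb E\,e^{\sqrt t\,g\cdot x}(t\kappa+\sqrt t\,g)^2=t^2e^{t/2}\Bigl((\kappa+x)^2+\frac{n+1}t\Bigr).$$
Also $\mathbb E\,e^{\sqrt{J_{ij}}\,g\cdot(x_i+x_j)}=e^{J_{ij}(1+x_i\cdot x_j)}$. Up to a constant, the result is the stated integral with $(n+1)/t$ added to each factor. Now let $t\to\infty$. Both limits are positive at real arguments, so Hurwitz's theorem applies to them. ∎

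Let $n\ge2$. If probe $t$ measures coordinate $b$ of agent $i$, put
$$\alpha_t^\pm=\tfrac12(1\pm x_i^b),\qquad\psi_t=\tfrac12(x_i^0+\mathrm ix_i^1).$$
Note that $|\psi_t|^2\le\alpha_t^+\alpha_t^-\le\frac14$.

**Proposition 10.** For any set of probes and any signs $\sigma_t$, the polynomial
$$\int\prod_t\bigl(\alpha_t^{\sigma_t}+w_t\psi_t+w_t'\bar\psi_t+w_tw_t'\alpha_t^{-\sigma_t}\bigr)d\mu$$
has no zeros when all variables have positive real parts.

*Proof.* Let
$$\kappa=\frac{(w+w')e_0+\mathrm i(w-w')e_1+\sigma_t(1-ww')e_b}{1+ww'}.$$
Then $\kappa^2=1$, and the factor of probe $t$ equals $\frac14(1+ww')(\kappa+x_i)^2$.

Put $p=\operatorname{Re}w$, $p'=\operatorname{Re}w'$ and $D=\frac12|1+ww'|^2$. The two numbers $D(\operatorname{Re}\kappa^0\pm\operatorname{Im}\kappa^1)$ are $p+|w|^2p'$ and $p'+|w'|^2p$. They are positive, and by the Cauchy–Schwarz inequality their product is at least
$$(p|w'|+p'|w|)^2>(\operatorname{Im}ww')^2=(D\operatorname{Im}\kappa^b)^2.$$
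Hence $\kappa\in\mathcal T$. Apply Proposition 9 and let $k\to0$. The limit has a positive constant term, so it is not identically zero. ∎

## V. Absence of Bottlenecks

Sections V-A and V-B prove, for $n\ge2$ and $n=1$ respectively, that
$$\operatorname{Var}\varphi\lesssim\sum_{r=1}^T\mathsf V(\varphi\mid\sigma_{-r}).\tag{4}$$
Adding $N^{-2}$ to every $J_{ij}$, $i\ne j$, changes the joint density of $(x,\sigma)$ by a bounded factor. In these two sections we may therefore assume that $J_{ij}\ge N^{-2}$ for all $i\ne j$, while still $\sum_{i<j}J_{ij}\le L$.

### A. From the Sphere to the Circle

**Proposition 11** (J. Ginibre [24]). For angles with density proportional to $\exp\sum_{i<j}K_{ij}\cos(s_i-s_j)$, where all $K_{ij}\ge0$, each expectation $\mathbb E\cos(s_i-s_j)$ is nondecreasing in every coupling.

**Proposition 12.** Let $\nu$ be the law of $x$ given the outcomes of any set of probes. Then $\mathbb E_\nu\bar\psi_r\psi_t$ is real and $\mathbb E_\nu\bar\psi_r\psi_t\gtrsim1$ for all $r,t$.

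*Proof.* The expectation is real because $\nu$ is invariant under $x^1\mapsto-x^1$.

Given the other agents, one state $x$ has density $p$ proportional to $e^{h\cdot x}$ times at most $T$ factors $1\pm x^b$, where $|h|\le L$. The vector field $Y=x^0\nabla x^0$ satisfies
$$\operatorname{div}Y=1-(n+1)(x^0)^2,\quad Y\cdot\nabla(h\cdot x)\ge-L|x^0|,\quad Y\cdot\nabla\log(1\pm x^b)\ge-\tfrac12(x^0)^2.$$
Since $\int\operatorname{div}(pY)=0$, the conditional moment $m^2=\mathbb E(x^0)^2$ obeys $1\le(n+1+T/2)m^2+Lm$. So $|\psi|^2$ has conditional mean $\gtrsim1$ at each agent. This settles the case where $r$ and $t$ probe the same agent. For different agents it gives $\mathbb E_\nu|\psi_r|^2|\psi_t|^2\gtrsim1$.

Given $y$, the angles form a system as in Proposition 11. The coupling between the two agents is at least $K=4N^{-2}|\psi_r||\psi_t|\le1$. Deleting all other couplings bounds the mean cosine from below by the Bessel ratio $I_1(K)/I_0(K)\ge K/4$. Hence $\mathbb E_\nu\bar\psi_r\psi_t\ge N^{-2}\mathbb E_\nu|\psi_r|^2|\psi_t|^2$. ∎

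**Proposition 13.** Inequality (4) holds for $n\ge2$.

*Proof.* Reveal the probes in order. Let $\nu$ be the law of $x$ given $\sigma_{<r}$, and let $p_\pm=\mathbb E_\nu\alpha_r^\pm$. Orthogonality of martingale increments gives
$$\operatorname{Var}\varphi=\mathsf V(\varphi\mid\sigma)+\sum_r\mathbb E\,\frac{\operatorname{Cov}_\nu(\varphi,\alpha_r^+)^2}{p_+p_-}.$$
It suffices to show, for fixed $r$ and $\sigma_{<r}$, that
$$\operatorname{Cov}_\nu(\varphi,\alpha_r^+)^2\lesssim p_+p_-\,\mathsf V_\nu(\varphi\mid\sigma_{>r}).\tag{5}$$
We split $\alpha_r^+-p_+$ into pieces of mean zero, one for each value of $\sigma_{>r}$.

*The splitting.* Define polynomials in $\epsilon$, whose coefficients are functions of $x$, by
$$\Phi_r=\bar\psi_r+\epsilon(p_-\alpha_r^+-p_+\alpha_r^-)-\epsilon^2p_+p_-\psi_r,\qquad\Phi_t=\Phi_{t-1}\,(\alpha_t^{\sigma_t}+\epsilon c_t\psi_t)\quad(t>r).$$
Write $\Phi_t^{(k)}$ for the coefficient of $\epsilon^k$. The numbers $c_t$ are chosen recursively:
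$$Z_t=\mathbb E_\nu\psi_t\Phi_{t-1}^{(0)},\quad\delta_t=\mathbb E_\nu\alpha_t^+\Phi_{t-1}^{(1)},\quad q_t=\mathbb E_\nu\bar\psi_t\Phi_{t-1}^{(2)},\quad c_t=-\sigma_t\frac{\delta_t}{Z_t}.$$
The first three depend only on $\sigma_{r+1},\dots,\sigma_{t-1}$. All are real by symmetry, and $Z_t>0$ by Proposition 12.

Since $c_t$ is odd in $\sigma_t$,
$$\sum_{\sigma_t}\Phi_t=\Phi_{t-1}.\tag{6}$$
Moreover $\mathbb E_\nu\Phi_t^{(1)}=0$ for all $t\ge r$. This is clear for $t=r$, and by induction $\mathbb E_\nu\Phi_t^{(1)}=\sigma_t\delta_t+c_tZ_t=0$.

*The cost of one step.* Consider the polynomial
$$Q=\mathbb E_\nu\Bigl[(\bar\psi_r+a\alpha_r^++b\alpha_r^-+ab\psi_r)\prod_{r<l<t}(\alpha_l^{\sigma_l}+w_l\psi_l)\,(\bar\psi_t+a'\alpha_t^++b'\alpha_t^-+a'b'\psi_t)\Bigr].$$
It arises from Proposition 10 by setting variables to zero and inverting $w_r'$ and $w_t'$. Its coefficient of $aa'$ is positive, so it has no zeros when all variables have positive real parts.

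The law $\nu$ is invariant under rotations of the $(e_0,e_1)$-plane. Only terms with equally many factors $\psi$ and $\bar\psi$ survive, so $Q$ is homogeneous of degree two. It therefore has no zeros when all variables have positive imaginary parts.

Put $a=p_-$, $b=-p_+$, $w_l=c_l$, $a'=z+v$ and $b'=z-v$, where $v=\delta_t/Z_t$. Then
$$Q=q_t+2v\delta_t+(z^2-v^2)Z_t=Z_tz^2+q_t+\delta_t^2/Z_t.$$
By Hurwitz's theorem this has no zero with $\operatorname{Im}z>0$. Hence $\delta_t^2/Z_t\le-q_t$. Summing with the help of (6) gives
$$\sum_{\sigma_{r+1},\dots,\sigma_{t-1}}\frac{\delta_t^2}{Z_t}\le-\mathbb E_\nu\bar\psi_t\Phi_r^{(2)}=p_+p_-\mathbb E_\nu\bar\psi_t\psi_r\le\frac{p_+p_-}4.\tag{7}$$
Thus the earlier corrections do not increase the bound on the cost of a later one.

*The total cost.* Let $\Pi=\prod_{t>r}\alpha_t^{\sigma_t}$, and let $\Pi_t$ be the same product without factor $t$. Then
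$$\Phi_T^{(1)}=(\alpha_r^+-p_+)\Pi+\sum_{t>r}c_t\bar\psi_r\psi_t\Pi_t.$$
These functions have mean zero. By (6), their sum over $\sigma_{>r}$ is $\alpha_r^+-p_+$. In each term of the covariance we may thus subtract from $\varphi$ its conditional mean given $\sigma_{>r}$. The Cauchy–Schwarz inequality yields
$$\operatorname{Cov}_\nu(\varphi,\alpha_r^+)^2\le\mathsf V_\nu(\varphi\mid\sigma_{>r})\sum_{\sigma_{>r}}\mathbb E_\nu\frac{|\Phi_T^{(1)}|^2}{\Pi}.$$
Since $\operatorname{Var}_\nu\alpha_r^+\le p_+p_-$ and $|\psi_t|^2\le\alpha_t^{\sigma_t}$, the last sum is at most
$$(T+1)\Bigl(p_+p_-+\sum_{t>r}\sum_{\sigma_{>r}}c_t^2\,\mathbb E_\nu\Pi_t\Bigr).$$
Proposition 12 gives $\mathbb E_\nu\Pi_t\lesssim\mathbb E_\nu\bar\psi_r\psi_t\Pi_t$. Summing the right side over $\sigma_{>t}$ gives $Z_t$, and $\sum_{\sigma_t}c_t^2Z_t=2\delta_t^2/Z_t$. Now (7) implies (5). ∎

### B. From the Circle to Signs

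**Proposition 14.** Let $P$ be a law on $\{0,1\}^m$. Suppose that a random sequence $b_0,\dots,b_K$ has independent ends with law $P$, and that consecutive terms differ in at most one coordinate. Suppose also that every term has law at most $\Lambda P$. Then, for $b\sim P$ and every $g$,
$$\operatorname{Var}g\le2\Lambda K^2\sum_r\mathsf V(g\mid b_{-r}).$$

*Proof.* We have $2\operatorname{Var}g\le K\sum_t\mathbb E(g(b_t)-g(b_{t-1}))^2$. A given step from $b$ to $b'$ has probability at most
$$\Lambda\min\{P(b),P(b')\}\le2\Lambda\frac{P(b)P(b')}{P(b)+P(b')}.$$
The last fraction is the weight of $(g(b)-g(b'))^2$ in $\sum_r\mathsf V(g\mid b_{-r})$. Each pair can be crossed in two directions. ∎

**Proposition 15.** Inequality (4) holds for $n=1$.

*Proof. Gaussian representation.* Let $A=(I-J/2M)^{-1}$. The Neumann series shows that its entries lie in $[1/(2MN^2),2]$. Take independent Gaussian vectors $\xi^0,\xi^1\in\mathbb R^N$ with covariance $A/2$, and put $\xi_i=(\xi_i^0,\xi_i^1)$. Weight their law by $\prod_i|\xi_i|^{2M}$. The directions $x_i=\xi_i/|\xi_i|$ then have density proportional to
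$$\mathbb E\exp\sum_{i<j}J_{ij}\frac{\sqrt{R_iR_j}}M\,x_i\cdot x_j,$$
where the $R_i$ are independent Gamma variables of shape $M+1$ and unit scale.

The exponent differs from $H$ by at most $W=\sum_{i,j}J_{ij}|R_i/M-1|$. By convexity $\mathbb Ee^W\le\mathbb Ee^{2L|R_1/M-1|}$, which is bounded since $M\ge L^5$. Also $\mathbb Ee^{-W}\ge1/\mathbb Ee^W$. We may thus replace $\mu$ by this law.

For a permutation $\pi$ of the probes, let $w(\pi)\propto\prod_pA_{i_p,i_{\pi(p)}}$, normalized to a probability. Here $i_p$ is the agent of probe $p$. Wick's formula gives the law of the outcomes:
$$P(\sigma)\propto\mathbb E\prod_p(\xi_{i_p}^{\sigma_p})^2\propto\sum_{\pi:\ \sigma\circ\pi=\sigma}2^{-\operatorname{cyc}\pi}\,w(\pi),$$
where $\operatorname{cyc}\pi$ is the number of cycles. So $\sigma$ is obtained by drawing $\pi\sim w$ and coloring each cycle by a fair coin. Composing $\pi$ with a transposition changes $w(\pi)$ by a factor $\lesssim1$.

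*A path of permutations.* We use the unwinding of [22]. Draw $\pi,\pi'\sim w$ independently and view them as bipartite matchings. Process the alternating cycles of their union in the order of their least rows.

Write one such cycle as $\pi(p_l)=q_l$ and $\pi'(p_l)=q_{l+1}$ for $1\le l\le k$, where $q_{k+1}=q_1$ and $p_1$ is least. At stage $j\in\{1,\dots,k\}$, use $\pi'$ on the earlier cycles and on $p_1,\dots,p_{j-1}$. Send $p_j$ to $q_1$, and use $\pi$ elsewhere. This gives a sequence $\pi=\pi_1,\dots,\pi_T=\pi'$ whose consecutive terms differ by at most a transposition.

Define a complementary permutation $\tilde\pi_t$. It sends $p_1$ to $q_{j+1}$, uses $\pi$ on the earlier cycles and on $p_2,\dots,p_j$, and uses $\pi'$ elsewhere. The union of $\pi_t$ and $\tilde\pi_t$ differs from that of $\pi$ and $\pi'$ by exchanging the ends of two edges. Hence $w(\pi)w(\pi')\lesssim w(\pi_t)w(\tilde\pi_t)$. The data $(\pi_t,\tilde\pi_t,p_1,p_j)$ determine the original union, the current cycle, and then $(\pi,\pi')$. Summing over $\tilde\pi_t,p_1,p_j$ shows that the law of $\pi_t$ is $\lesssim w$.

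*A path of colorings.* Color the cycles of $\pi_1$ by fair coins. At each transposition, keep the colors of the unaffected cycles and toss new coins for the new ones. After reaching $\pi'$, toss new coins for its cycles one at a time. The first and last colorings are independent with law $P$.

Two consecutive colorings agree outside one cycle of a permutation $\rho$. This is $\pi_t$ or $\pi_{t+1}$, whichever contains the merged cycle, or $\pi'$ in the last phase. Each coloring changes color at most twice along that cycle. Pass from one to the other by recoloring one probe at a time along the cycle, padding with idle steps to length $T$.

Every intermediate coloring $\sigma$ has at most six probes $p$ with $\sigma_{\rho(p)}\ne\sigma_p$. Given $(\pi,\pi')$, each of its values has probability at most $2^{1-\operatorname{cyc}\rho}$, since the other cycles are colored uniformly.

There are equally many changes from $0$ to $1$ as from $1$ to $0$. So at most three transpositions turn $\rho$ into a permutation that preserves $\sigma$. This repair changes $2^{-\operatorname{cyc}\rho}w(\rho)$ by a factor $\lesssim1$, and each result has $\lesssim1$ preimages. Every intermediate coloring therefore has law $\lesssim P$.

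Apply Proposition 14 to $g=\mathbb E(\varphi\mid\sigma)$. Then use $\operatorname{Var}\varphi=\operatorname{Var}g+\mathsf V(\varphi\mid\sigma)$ and $\mathsf V(g\mid\sigma_{-r})\le\mathsf V(\varphi\mid\sigma_{-r})$. ∎

### C. Signs and Single Agents

We return to the original couplings. The next result is the weighted form of the theorems of Guo and Jerrum [11] and Ullrich [12]. We include their argument for completeness.

**Proposition 16.** For every axis $a$, $\mathsf R_a(\varphi)\lesssim\mathsf W_a(\varphi)$.

*Proof.* Condition on the components orthogonal to $a$. The signs of $a\cdot x_i$ form an Ising model with couplings $K_e=J_{ij}|a\cdot x_i||a\cdot x_j|$. The open set $\omega$ of Algorithm 3 has the random-cluster law
$$P(\omega)\propto2^{k(\omega)}\prod_{e\in\omega}(e^{2K_e}-1),$$
where $k(\omega)$ counts components. Given $\omega$, the components carry independent fair signs [25].

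Give an edge set $\zeta$ the weight $w(\zeta)=\prod_{e\in\zeta}\tanh K_e$. Let $Z_S$ be the total weight of the sets whose odd vertices are $S$. The ratio $Z_S/Z_\emptyset$ is a spin correlation, so it is at most one.

Draw independent even sets $\eta,\eta'$ with law $w/Z_\emptyset$. Change $\eta$ into $\eta'$ one edge at a time, along Euler tours determined by $\eta\oplus\eta'$. Each intermediate set $\eta_t$ has at most two odd vertices, and $\eta\oplus\eta'\oplus\eta_t$ has the same ones. For fixed $t$ these two sets determine $(\eta,\eta')$ and have the same product of weights. Hence $\Pr(\eta_t=\zeta)\le w(\zeta)/Z_\emptyset$.

Let $B$ contain each edge independently with probability $\tanh K_e$. A set $\omega$ contains $2^{|\omega|-N+k(\omega)}$ even subsets, and at most that many subsets with any given odd vertices. It follows that $\eta\cup B$ has law $P$, as in [26], and that $\eta_t\cup B$ has law at most $N^2P$. Complete this path by changing $B$ into an independent copy, one edge at a time.

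For $g=\mathbb E(\varphi\mid\omega)$, Proposition 14 now gives $\operatorname{Var}g\lesssim\sum_e\mathsf V(g\mid\omega_{-e})$. Adding an edge to $\omega$ conditions the signs on an event of probability at least $1/2$. Thus $(g(\omega\cup e)-g(\omega))^2\le2\operatorname{Var}(\varphi\mid\omega)$, and $\operatorname{Var}\varphi\lesssim\mathsf V(\varphi\mid\omega)$.

Finally, the Efron–Stein inequality over the components bounds $\mathsf V(\varphi\mid\omega)$ by $N$ times the conditional Dirichlet form of the move. Average over the conditioning. ∎

**Proposition 17.** $\mathsf G(\varphi)\lesssim\mathsf W(\varphi)$.

*Proof.* Given the other agents, one state $x$ has law $\lambda(dx)\propto e^{h\cdot x}dx$ with $|h|\le L$. We first note that
$$\operatorname{Var}_\lambda\varphi\le C\,\mathbb E_\lambda|\nabla\varphi|^2\tag{8}$$
for an absolute $C$. For $n\ge2$, the angle from $h$ has a unimodal density. It is independent of the remaining direction, which is uniform on $\mathcal S^{n-1}$. For $n=1$, the signed angle has a unimodal density. A unimodal law on an interval of length at most $2\pi$ has Poincaré constant at most $4\pi^2$, as one sees by integrating the derivative from the mode. The uniform law on $\mathcal S^{n-1}$ has Poincaré constant at most one. Now (8) follows from (1).

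Let $t=L^4$, let $k(x,z)\propto e^{tx\cdot z}$ be a probability density in $z$, and put $\tilde\varphi=\int k\varphi\,dz$. Both $(\varphi-\tilde\varphi)^2$ and $t^{-2}|\nabla\tilde\varphi|^2$ are at most $\int k(x,z)(\varphi(x)-\varphi(z))^2dz$. Applying (8) to $\tilde\varphi$ gives
$$\operatorname{Var}_\lambda\varphi\lesssim\iint k(x,z)(\varphi(x)-\varphi(z))^2\,\lambda(dx)\,dz.\tag{9}$$

The random reflection $z=x-2(a\cdot x)a$ is isotropic about $x$. Its length $r=2|a\cdot x|$ has density proportional to $(1-r^2/4)^{(n-2)/2}$, which exceeds an absolute constant for $r\le2L^{-3/2}$. Relative to this law, $k$ has density $g(r)/\mathbb Eg$, where $g(r)=r^{n-1}e^{-tr^2/2}$.

The maximum of $g$ is at $r_*=\sqrt{(n-1)/t}\le L^{-3/2}$. We have $(\log g)''\le-t$ everywhere and $(\log g)''\ge-2t$ beyond $r_*$. Hence $\mathbb Eg\gtrsim g(r_*)$ and $g(r)\lesssim g(r_*)e^{-Lr}$. So the relative density is $\lesssim e^{-Lr}$.

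Given $a$, Algorithm 3 reflects this agent alone with probability at least $e^{-Lr}/N$. The average of (9) over the other agents is therefore $\lesssim\mathsf W(\varphi)$. ∎

### D. Proof of Main Theorem

*Proof of Theorem 7.* Propositions 6, 13 and 15 show that for every $n$,
$$\operatorname{Var}\varphi\lesssim\mathsf V(\varphi\mid y)+\mathsf G(\varphi).\tag{10}$$
If $n=1$, the signs of $x^0$ and those of $x^1$ are independent given $y$. By (1),
$$\operatorname{Var}\varphi\lesssim\mathsf R_{e_0}(\varphi)+\mathsf R_{e_1}(\varphi)+\mathsf G(\varphi).\tag{11}$$

If $n\ge2$, the angles given $y$ form an instance of System 1 on the circle. Its couplings are
$$J_{ij}\sqrt{1-|y_i|^2}\sqrt{1-|y_j|^2}\le J_{ij}.$$
Apply (11) to this instance and average over $y$. The averaged sign forms are $\mathsf R_{e_0}$ and $\mathsf R_{e_1}$, and the averaged single-agent form is at most $\mathsf G$. With (10), this proves (11) for every $n$.

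Since $\mu$ is rotation invariant, (11) holds with any orthonormal pair in place of $e_0,e_1$. Average over the pair and apply Propositions 16 and 17 to get $\operatorname{Var}\varphi\lesssim\mathsf W(\varphi)$. Running Algorithm 2 as well only adds a nonnegative term to the Dirichlet form. ∎

## VI. Perspectives

### A. The Circle and the Sphere

Theorem 7 treats the circle like any other sphere. Without reflections they differ. On a long cycle graph, the relaxation time of Algorithm 2 grows exponentially in $\beta$ when $n=1$. For $n\ge2$ it is at most $C(N)\beta$, with $C(N)=e^{O(N\log N)}$ when $n=2$ [8]. At low noise, the trace computation of [1] leads to the correct order on every graph.

**Theorem 18.** There is an absolute constant $C$ with the following property. Let $n\ge2$, let the graph be connected with unit gains, and let $\beta\ge Cn^2N^8$. Then Algorithm 2 alone satisfies
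$$\frac{\beta N}{Cn}\le\tau\le C\beta N.$$

*Proof.* Let $A_b$ be the vector field $\nabla\sum_ix_i^b$, and let $d_b=A_bH+\operatorname{div}A_b$. Expanding $\mathbb E(A_b\varphi+d_b\varphi/2)^2\ge0$ and integrating by parts gives $\mathbb E(A_b\varphi)^2\ge\frac12\mathbb E\,\varphi^2A_bd_b$.

Put $\theta_{ij}=1-x_i\cdot x_j$ and $U=\beta\sum\theta_{ij}(n-2+\theta_{ij})$, with the sum over edges. Direct differentiation gives $\sum_bA_bd_b=2U-n^2N$. Since $\sum_b(A_b\varphi)^2\le N|\nabla\varphi|^2$,
$$N\,\mathsf D(\varphi)\ge\mathbb E\,\varphi^2\bigl(U-\tfrac12n^2N\bigr).\tag{12}$$

Let $v_i$ be the projection of $x_i$ orthogonally to $x_1$, and let $Q(v)=\sum|v_i-v_j|^2$, again over edges. Define
$$\mathcal K=\{Q(v)\le\varrho^2\text{ and }x_i\cdot x_1>0\text{ for all }i\},\qquad\varrho^2=c_1N^{-5/2},$$
where $c_1$ is a small absolute constant. We have $\sum|x_i-x_j|^2\le2N\sqrt{U/\beta}$. For large $C$, therefore, $U\le n^2N$ implies $x\in\mathcal K$.

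Condition on $\mathcal K$ and on $x_1$. Then $v$ ranges over an ellipsoid on which $|v_i|^2\le N\varrho^2$. With $z_i=\sqrt{1-|v_i|^2}$, its density is within a bounded factor of
$$\exp\Bigl(-\tfrac\beta2\Bigl(Q(v)+\sum(z_i-z_j)^2\Bigr)\Bigr).$$
On the ellipsoid, $\sum|z_i-z_j|=O(N^{3/2}\varrho^2)$. Any direction $u$ with $u_1=0$ has $\max_i|u_i|^2\le NQ(u)$. The Hessian of $\sum(z_i-z_j)^2$ is thus at least $-O(N^{5/2}\varrho^2)Q(u)\ge-Q(u)$. The negative exponent has Hessian at least $\beta/(2N^2)$, so the conditional Poincaré constant is bounded [23].

The law $\mu(\cdot\mid\mathcal K)$ arises by applying an independent uniform rotation to such a configuration. The Laplacian of $\mathsf{SO}(n+1)$ has spectral gap $n$, and the squared derivatives of $\varphi$ along its generators sum to at most $N|\nabla\varphi|^2$. By (1),
$$\mathbb E(\varphi-m)^2\mathbf 1_{\mathcal K}=O(N)\,\mathsf D(\varphi),\qquad m=\mathbb E(\varphi\mid\mathcal K).$$
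Applying (12) to $\varphi-m$ gives
$$\mathbb E(\varphi-m)^2\mathbf 1_{\mathcal K^c}\le\mathbb E(\varphi-m)^2\mathbf 1_{\mathcal K}+2\mathsf D(\varphi)/n^2.$$
This proves the upper bound.

For the lower bound, (12) with $\varphi=1$ and Markov's inequality give $\mu(\mathcal K)\ge\frac12$. Hence $\varphi=\sum_ix_i^0$ has variance at least of order $N^2/n$, while $\mathsf D(\varphi)\le N$. ∎

**Remark 19.** We do not prove a polynomial bound for Algorithm 2 alone at intermediate noise, and that problem of [8] remains open. Inequalities (8) and (11) show that any obstruction must come from resampling the signs of two coordinates.

### B. Sampling and the Partition Function

**Corollary 20.** Assume exact real arithmetic, elementary functions, and uniform and Gaussian random numbers. Then $\mu$ can be sampled within total variation distance $\epsilon$ in expected time polynomial in $L$ and $\log(1/\epsilon)$. The integral $\int e^Hdx$ can be estimated within a factor $1\pm\epsilon$, with probability at least $3/4$, in expected time polynomial in $L$ and $1/\epsilon$.

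*Proof.* Run Algorithm 3 from uniform states for time $L^c(L+\log(1/\epsilon))$. For the second claim, let $m=\lceil L\rceil$. The integral is the product over $0\le k<m$ of the means of $e^{H/m}$ under the couplings $kJ/m$. Each of these random variables lies in $[1/e,e]$, so polynomially many samples estimate every factor within $1\pm\epsilon/(4m)$. ∎

A fixed leader, that is, an external field with a common direction, is covered too. Treat the leader as one more agent, and rotate each sample so that the leader takes its prescribed state.

## VII. Conclusions

With cluster reflections, noisy consensus reaches its stationary law in polynomial time on every undirected graph, at every noise level and on every sphere. In statistical mechanics this bounds the relaxation time of Wolff's algorithm for all ferromagnetic $O(n+1)$ models, uniformly in the number of components. The exponent obtained here is large and has not been optimized. For $n\ge2$ the reflections are unnecessary at low noise. Whether they are unnecessary at every noise level is the main remaining question.
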